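\documentclass[11pt,a4paper]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thrm}{Theorem}[section]
\newtheorem{lmm}[thrm]{Lemma}
\theoremstyle{definition}
\newtheorem{rmrk}[thrm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\Gc}{\Gamma_{\mathrm{c}}}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\sat}{sat}

\begin{document}
\title{Stationary boundary feedback stabilization of the incompressible Euler equations in $3$D}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A perfect fluid in a smooth bounded three-dimensional domain is globally stabilized to rest by a continuous, time-independent boundary feedback. The controls may act on any open set that meets all components of the boundary, which is a necessary condition. Closed-loop solutions are global and decay like $1/t$ in $W^{2,p}$, $p>3$. Stationary boundary feedbacks were previously constructed in the plane, by Coron and Glass. The main new tool is a nonlocal inflow condition for the vorticity that propagates regularity however the normal velocity changes sign. It removes the small scales. The large scales are deleted by a divide-and-control argument borrowed from ideal magnetohydrodynamics.
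\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}
We ask whether a three-dimensional perfect fluid can be brought to rest, in a stable way, by a regulator that acts on a small part of the wall and knows only the current state. Let $\Omega\subset\R^3$ be a smooth bounded connected domain with boundary $\Gamma$ and outward unit normal $n$. The velocity $u$ and the pressure $\pi$ obey
\begin{equation}\label{euler}
\partial_tu+(u\cdot\nabla)u+\nabla\pi=0,\qquad \dv u=0,\qquad u\cdot n=0\ \text{ on }\Gamma\setminus\Gc,
\end{equation}
where $\Gc\subset\Gamma$ is open and meets every connected component of $\Gamma$. On $\Gc$ one controls the normal velocity and, where fluid enters, the tangential part of the vorticity $\omega=\curl u$.

In two dimensions, stationary stabilizing feedbacks were found by Coron \cite{C99} and Glass \cite{G05}. In three dimensions, \eqref{euler} is exactly controllable \cite{G00}, but to our knowledge the boundary stabilization problem has remained open. Two obstacles are specific to this case. First, the vorticity has to stay more than continuous, and divergence-free, at points where inflow, outflow and wall meet. Second, the planar proofs use a steady potential flow without stagnation points, which is built with two-dimensional tools.

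\paragraph{Notations.} Fix $p\in(3,\infty)$ and write $\|\cdot\|_{j,p}$ for the $W^{j,p}$ norm. After shrinking $\Gc$, we assume that it consists of one small disc in each component of $\Gamma$. Set
\begin{gather*}
\cG=\Big\{g\in C^2(\Gamma):\ \supp g\subset\overline{\Gc},\ \int_\Gamma g=0\Big\},\\
X=\{u\in W^{2,p}(\Omega;\R^3):\ \dv u=0,\ u\cdot n\in\cG\},\qquad Y=\{v\in X:\ v\cdot n=0\},
\end{gather*}
with $\|u\|_X=\|u\|_{2,p}+\|u\cdot n\|_{C^2}$. Let $P$ be the Leray projector. For $g\in\cG$, let $Hg$ be the gradient of a harmonic function with normal derivative $g$. Then $u=Pu+H(u\cdot n)$, and the Euler equations become
\begin{equation}\label{lamb}
\partial_tv+P(\curl v\times u)=0,\qquad v=Pu.
\end{equation}

\subsection{The inflow law}\label{sec:law}
Each closed disc of $\Gc$ lies in an open set where, after a rigid motion, $\Omega=\{x_3>\rho(x')\}$ with $x'=(x_1,x_2)$. We take these sets disjoint, call their union $U$, and flatten them by the volume-preserving maps $(x',x_3-\rho(x'))$. Let $\HH$ be the disjoint union of the resulting half-spaces $\{x_3>0\}$. For a vector field $f$ supported in $U$, its push-forward to $\HH$ is denoted by $f^\flat$. This operation commutes with the divergence and with Lie brackets.

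Fix $\varphi_0,\varphi,\varphi_1\in C_c^\infty(U)$ such that $\varphi_0=1$ near $\overline{\Gc}$, $\varphi=1$ near $\supp\varphi_0$, and $\varphi_1=1$ near $\supp\varphi$. We abbreviate $\widehat b=(\varphi_1b)^\flat$. With $\Lambda=(1-\Delta_{x'})^{1/2}$, define for $f=(f',f_3)$ on $\HH$
\begin{equation}\label{L}
\begin{aligned}
(\cL f)'&=-\partial_3f'+(\Lambda-\Lambda^{-1}\nabla'\dv')f'-(1-\Lambda^{-2})\nabla'f_3,\\
(\cL f)_3&=-\dv f+\Lambda^{-1}f_3 .
\end{aligned}
\end{equation}
Thus $\cL=-\partial_3+T$, where $T$ is a matrix of first-order Fourier multipliers in $x'$. For a field $f$ on $\Omega$, put
\[
\cA f=\big(\cL(\varphi f)^\flat\big)'.
\]
Our inflow law prescribes $\cA\omega$. As this function is only in $L^p$, its boundary values are understood in the usual sense of transport theory. Let $O$ be $\Omega$ or $\HH$, let $I$ be a time interval, and let $b\in C(I;C^1_b(\overline O))$. Suppose that $z$ and $G=\partial_tz+b\cdot\nabla z$ lie in $L^\infty_{\rm loc}(I;L^p(O))$. We say that \emph{$z=k$ on the inflow} if
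\begin{equation}\label{trace}
\iint_{I\times O}z\,(\partial_t\psi+\dv(b\psi))+G\psi=\iint_{I\times\partial O}(b\cdot n)\,k\psi
\end{equation}
for all $\psi\in C^1_c(\mathring I\times\overline O)$ whose support meets the boundary only inside $\{b\cdot n<0\}$. If $z$ is $W^{1,p}$ in $(t,x)$, this says that its ordinary trace equals $k$ there. For $z=\cA f$ and a drift $b$ on $\Omega$, the definition is applied on $\HH$ with $\widehat b$. Lemma~\ref{lem:L} shows that it makes sense for $z=\cA\omega$ whenever $u\in C(I;X)$ solves \eqref{euler}.

\subsection{Boundary stabilization}
We close the loop by
\begin{equation}\label{closed}
\partial_t(u\cdot n)=F_1(u)\ \text{ on }\Gamma,\qquad \cA\omega=F_2(u)\ \text{ on the inflow}.
\end{equation}
A \emph{solution} on $[0,t_*)$ is a function $u\in C([0,t_*);X)$ satisfying \eqref{euler} and \eqref{closed}.

\begin{thrm}[Main result]\label{thm:main}
There exist $C>0$ and continuous maps
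\[
F_1\colon X\to\cG,\qquad F_2\colon X\to C(\overline{\Gc};\R^2),
\]
locally Lipschitz on $X\setminus\{0\}$ and positively homogeneous of degrees $2$ and $1$, with the following properties. For each $u_0\in X$, the system \eqref{euler}, \eqref{closed} has a solution with $u(0)=u_0$. Every such solution extends to $[0,\infty)$ and satisfies
\begin{equation}\label{decay}
\|u(t)\|_X\le\frac{C\|u_0\|_X}{1+t\|u_0\|_X}.
\end{equation}
\end{thrm}

There is no condition on the topology of $\Omega$, and no smallness or compatibility condition on $u_0$. In particular, all impermeable states $u_0\in Y$ are admissible.

\begin{rmrk}
For smooth solutions, and in the flat coordinates, the vorticity equation turns the inflow law into
\[
\partial_t\omega'+u'\cdot\nabla'\omega'-\omega\cdot\nabla u'=u_3\Big(F_2(u)-\big(T(\varphi\omega)^\flat\big)'\Big)\qquad\text{where }u_3>0 .
\]
So, as in \cite{C99}, the feedback prescribes the time derivative of the incoming vorticity.
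\end{rmrk}

\begin{rmrk}
The assumption on $\Gc$ is necessary. On an impermeable component of $\Gamma$, Kelvin's theorem conserves $\int|\omega\cdot n|$, which prevents decay.

The rate is optimal as well, among feedbacks with $\|u(t)\|_X\le C\|u_0\|_X$. Indeed, let $u_0=\varepsilon u_*$ with $\curl u_*(x_0)\ne0$ at some $x_0\in\Omega$. The particle starting at $x_0$ stays in $\Omega$ for $t\le c/\varepsilon$, and the size of its vorticity remains at least $c'\varepsilon$. Hence no uniform bound better than $C/t$ holds.
\end{rmrk}

\subsection{Earlier work, ingredients, and outlook}
The exact controllability of perfect fluids was proved by the return method in \cite{C96,G00}; see \cite{C07,G12} for surveys. Coron \cite{C99} stabilized simply-connected planar flows, using a potential flow whose strength is proportional to the size of the vorticity. Glass \cite{G05} treated multiply-connected planar domains. In both works the vorticity is measured in the supremum norm. Open-loop stabilization in a planar strip is studied in \cite{N13}. Recent related results concern the global controllability of viscous fluids \cite{LLWZ} and the interior stabilization of continuity equations \cite{KM}. The three-dimensional inflow--outflow problem is known to be locally solvable when the inflow occupies whole boundary components \cite{AKM,GKM}, and for analytic data \cite{KOS}. Neither setting is suited to controls on a small patch.

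Our starting point is Rissel's divide-and-control strategy for planar ideal magnetohydrodynamics \cite{R}. There, a frozen-in field is carried by a time-periodic curl-free flow. Its \emph{potential} is split by a partition of unity, and the pieces are switched off in the control zone, so that the divergence constraint is never violated. The procedure is restarted after each period. Related cutoff arguments appear in \cite[Appendix]{CMS} and, in three dimensions, in \cite{KO}. We apply this idea to the vorticity, whose potential is the velocity. It yields a feedback for finitely many modes, refreshed once per cycle.

Two further ingredients are needed.
\begin{itemize}
\item The operator $\cL$ is an isomorphism from $W^{1,p}$ onto $L^p$ \emph{without boundary conditions}, and its third component is the divergence up to lower order. So the $W^{1,p}$ theory for the vorticity reduces to transport in $L^p$, where grazing trajectories do no harm. We build $\cL$ from the classical order-reducing operator $\Lambda-\partial_3$ (cf.\ \cite{Gr}).
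\item Steady flushing flows are hard to obtain in three dimensions (see the discussion in \cite{KO}). We use a periodic one and store its phase in the normal velocity. A finite-dimensional clock would have stationary states, for the topological reason behind Brockett's condition \cite{Br}. Ours lives in the sequence space $c_0$. It is a variant of a function introduced in \cite{CDHS} to prove lower bounds in optimization.
\end{itemize}

Some questions are left open. As in \cite{C99,G05}, we do not prove uniqueness for the closed loop, which is why \eqref{decay} is established for all solutions. Also, the normal velocity is part of the state here, and the control is its time derivative. We do not know whether $u\cdot n$ can instead be assigned as a function of $Pu$ alone.

\subsection{Organization}
In Section~\ref{sec:global}, the feedback is defined and Theorem~\ref{thm:main} is deduced from three auxiliary theorems. These are proved in Section~\ref{sec:aux}.

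\section{Flushing implies stabilization}\label{sec:global}
\subsection{Auxiliary problems}
Call a drift $b$ \emph{admissible} on a compact interval $I$ if $b\in C(I;C^1(\overline\Omega))\cap L^\infty(I;W^{2,p})$, $\dv b=0$, and $\supp(b\cdot n)\subset\overline{\Gc}$. For such $b$, consider
\begin{equation}\label{lin}
\partial_tw+P(\curl w\times b)=PF,\qquad \cA\curl w=k\ \text{ on the inflow},
\end{equation}
with $F\in L^\infty(I;W^{2,p})$ and $k\in L^\infty(I\times\Gc)$. Define
\[
[f]^p=\|\cA f\|_{L^p}^p+\|\nabla((1-\varphi)f)\|_{L^p}^p,\qquad \|w\|_Y^p=[\curl w]^p+\|w\|_{L^2}^p .
\]

\begin{thrm}[cf.\ Section~\ref{sec:setup}]\label{thm:apriori}
On $Y$, the norms $\|\cdot\|_Y$ and $\|\cdot\|_{2,p}$ are equivalent. If $w\in L^\infty(I;Y)\cap C(I;L^2)$ solves \eqref{lin}, then $w\in C(I;Y)$ and, for $s\le t$,
\begin{equation}\label{apriori}
\|w(t)\|_Y^p\le\|w(s)\|_Y^p+C\int_s^t\Big(\|b\|_{2,p}\big(\|w\|_Y^p+\|k\|_{L^\infty}^p\big)+\|F\|_{2,p}\|w\|_Y^{p-1}\Big).
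\end{equation}
\end{thrm}

\begin{thrm}[cf.\ Section~\ref{sec:exist}]\label{thm:exist}
Let $F_1\colon X\to\cG$ and $F_2\colon X\to C(\overline{\Gc};\R^2)$ be Lipschitz near $u_0\in X$. Then \eqref{euler}, \eqref{closed} has a solution with $u(0)=u_0$ on some time interval.
\end{thrm}

Fix an open set $\Gc'\Subset\Gc$ that meets every component of $\Gamma$. In the next statement, the time variable is the phase $\theta$.

\begin{thrm}[cf.\ Section~\ref{sec:divide}]\label{thm:flush}
There exist
\begin{itemize}
\item a smooth $1$-periodic $c\colon\R\to\cG$ with $\supp c(\theta)\subset\overline{\Gc'}$, defining $y(\theta)=Hc(\theta)$;
\item a finite-dimensional space $E\subset Y$ and a bounded linear map $S\colon Y\to E$;
\item $L\in\mathbb N$, a smooth $L$-periodic function $\beta\ge0$, and a smooth $L$-periodic family of linear maps $\cK(\theta)\colon E\to C(\overline{\Gc};\R^2)$;
\item constants $\varrho,C>0$ and $\nu\in(0,1/2]$,
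\end{itemize}
such that the following holds. If $b$ is admissible on $[\theta_0,\theta_1]$ with $\|b-y\|_{2,p}\le\varrho$, and $(v,\mu)\in C([\theta_0,\theta_1];Y\times E)$ solves
\begin{equation}\label{cycle}
\begin{gathered}
\partial_\theta v+P(\curl v\times b)=0,\qquad \partial_\theta\mu=-\beta(\theta)(\mu-Sv),\\
\cA\curl v=\cK(\theta)\mu\ \text{ on the inflow},
\end{gathered}
\end{equation}
then $\|v(\theta)\|_Y+\|\mu(\theta)\|_Y\le Ce^{-\nu(\theta-\theta_0)}\big(\|v(\theta_0)\|_Y+\|\mu(\theta_0)\|_Y\big)$.
\end{thrm}

\subsection{The feedback law}
We need a phase that can be advanced at unit speed from every state, by a bounded vector field that leaves large coordinates untouched.

\begin{lmm}\label{lem:clock}
There are smooth maps $\Theta\colon c_0\to\R$ and $V\colon c_0\to c_0$, each locally a function of finitely many coordinates, such that
\[
\|V\|_\infty\le1,\qquad \sum_jV_j\,\partial_j\Theta=1,\qquad V_j(\xi)=\partial_j\Theta(\xi)=0\ \text{ if }|\xi_j|\ge2 .
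\]
\end{lmm}
\begin{proof}
Take smooth, nonnegative, nondecreasing functions $\Psi,\Phi$ on $\R$. Let $\Psi=0$ on $(-\infty,1/2]$ and $\Psi=1$ on $[1,\infty)$. Let $\Phi'=1$ on $[-1,1]$ and $\Phi'=0$ outside $(-2,2)$. With the convention $\xi_0=1$, put
\[
\Theta(\xi)=\sum_{j\ge0}\big(\Psi(\xi_j)\Phi(\xi_{j+1})-\Psi(-\xi_j)\Phi(-\xi_{j+1})\big).
\]
The sum is locally finite on $c_0$, and
\[
\partial_j\Theta=\sum_\pm\big(\Psi(\pm\xi_{j-1})\Phi'(\pm\xi_j)+\Psi'(\pm\xi_j)\Phi(\pm\xi_{j+1})\big).
\]
All terms are nonnegative, and they vanish if $|\xi_j|\ge2$. For the first $j\ge1$ with $|\xi_j|<1$, one has $\partial_j\Theta\ge1$. Take $V_j=\partial_j\Theta/\sum_i(\partial_i\Theta)^2$.
\end{proof}

\paragraph{Coordinates on $X$.} In the flat coordinates, choose disjoint discs $B(x_j,r_j)$, $j\ge1$, inside a compact subset of $\Gc\setminus\overline{\Gc'}$. Let $J$ be the surface density. Let $e$ be smooth, supported in the open unit disc, orthogonal to all polynomials of degree at most two, and such that $\int e^2=1$. Set
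\[
g_j=J^{-1}r_j^2\,e\Big(\frac{\cdot-x_j}{r_j}\Big),\qquad \ell_j(g)=r_j^{-4}\int Jg\;e\Big(\frac{x'-x_j}{r_j}\Big)dx' .
\]
Then $\ell_i(g_j)=\delta_{ij}$, and $\xi\mapsto\sum\xi_jg_j$ is bounded from $c_0$ to $\cG$. By Taylor's formula, $g\mapsto(\ell_j(g))_j$ is bounded from $\cG$ to $c_0$. Hence $\cG_0=\bigcap_j\ker\ell_j$, which contains every $c(\theta)$, has a closed complement isomorphic to $c_0\cong\R\times E\times c_0$.

Let $\delta\in(0,1)$ be a parameter. Scale an isomorphism $\iota$ from $\R\times E\times c_0$ onto this complement so that
\[
\|H\iota(A,\mu,\zeta)\|_{2,p}\le\delta\max\{|A|,\|\mu\|_Y,\|\zeta\|_\infty\}.
\]
Every $u\in X$ is then uniquely written as
\[
u=v+Ha+H\iota(A,\mu,\zeta),\qquad (v,a,A,\mu,\zeta)\in Y\times\cG_0\times\R\times E\times c_0 .
\]
Here $A$ will be the speed of the flushing flow, $\zeta$ the clock, and $\mu$ a record of the large scales of $v$. With $R=8\max\{2,\sup_\theta\|c(\theta)\|_{C^2}\}$, let
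\[
W=(\|v\|_Y^p+\|\mu\|_Y^p)^{1/p},\qquad N=\max\{W/\delta,\ \|a\|_{C^2}/R,\ \|\zeta\|_\infty/R\}.
\]
The norm $\max\{N,|A|\}$ is equivalent to $\|u\|_X$.

\paragraph{Definition of $F_1$ and $F_2$.} If $A\le0$, set $\kappa=0$. If $A>0$, set
\[
\kappa=\min\{1,(2-N/A)_+\},\qquad \xi=\zeta/A,\qquad \theta=\Theta(\xi).
\]
Let $\sat\xi$ be the coordinatewise truncation of $\xi$ to $[-2,2]$. Given a second parameter $\lambda\ge2$, we impose
\begin{equation}\label{feedback}
\begin{aligned}
\dot A&=Q:=\lambda(2N-A)_+^2-\nu A|A|,\\
\dot a&=\kappa\big(Qc(\theta)+A^2c'(\theta)-A(a-Ac(\theta))\big),\\
\dot\zeta&=\kappa\big(Q\sat\xi+A^2V(\xi)-A^2(\xi-\sat\xi)\big),\\
\dot\mu&=-\kappa A\beta(\theta)(\mu-Sv).
\end{aligned}
\end{equation}
Products with $\kappa$ are read as zero when $\kappa=0$. Using these right-hand sides, define
\[
F_1(u)=\dot a+\iota(\dot A,\dot\mu,\dot\zeta),\qquad F_2(u)=\kappa\,\cK(\theta)\mu .
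\]
The factor $\kappa$ vanishes near every nonzero state with $A\le0$, so both maps are locally Lipschitz on $X\setminus\{0\}$. They have the stated homogeneity. Finally, $\|F_1(u)\|_{C^2}\le C\|u\|_X^2$ and $\|F_2(u)\|_{L^\infty}\le C\|\mu\|_Y$, which gives continuity at $0$.

\subsection{Completing the proof of Theorem~\ref{thm:main}}
The parameter $\delta$ is fixed in Step 2, independently of $\lambda$. Afterwards, $\lambda$ is fixed as in Step 1. Let $u$ be any solution. By \eqref{lamb}, \eqref{apriori} and \eqref{feedback}, the upper right Dini derivative of $W$ obeys
\begin{equation}\label{Wgrowth}
\frac{d^+W}{dt}\le C\big(\|u\|_{2,p}+|A|\big)W .
\end{equation}

\paragraph{Step 1. The speed overtakes the state.} Consider times at which $N>A$, and put $D=2N-A$. Then
\[
\max\{N,|A|\}\le D\le3\max\{N,|A|\},\qquad Q\ge(\lambda-1)D^2 .
\]
By \eqref{feedback}, \eqref{Wgrowth} and the choice of $R$, we have $d^+N/dt\le C_1D^2+Q/8$, where $C_1$ does not depend on $\lambda$. For large $\lambda$, it follows that
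\[
\frac{d^+(N-A)}{dt}\le C_1D^2-\frac78Q<0,\qquad \frac{d^+D}{dt}\le2C_1D^2-\frac34Q\le-D^2 .
\]
The first inequality shows that $\{N\le A\}$ is forward invariant. The second gives $1/D(t)\ge1/D(0)+t$, hence \eqref{decay}, until the time $t_0$ at which this set is reached.

Suppose that $t_0$ exists, and let $A_0=A(t_0)$. For $t\ge t_0$, the norm $\|u\|_X$ is comparable to $A$, and $|\dot A|\le(\lambda+1)A^2$. If $A_0=0$, then $u=0$ from $t_0$ on. Otherwise $A$ stays positive and
\begin{equation}\label{entry}
\frac1{A_0}\ge\frac{1}{C\|u_0\|_X}+t_0 .
\end{equation}

\paragraph{Step 2. Flushing.} For $t\ge t_0$, we have $\kappa=1$. Let $\tau=\int_{t_0}^tA$. Since $\dot A\ge-\nu A^2$, the function $Ae^{\nu\tau}$ is nondecreasing, so $A\ge A_0e^{-\nu\tau}$. Moreover,
\[
\dot\xi=AV(\xi)-(A+Q/A)(\xi-\sat\xi).
\]
Lemma~\ref{lem:clock} therefore gives $\dot\theta=A$, that is, $\theta=\theta(t_0)+\tau$. By \eqref{feedback}, the error $a-Ac(\theta)$ solves $\dot f=-Af$. So does each coordinate of $\zeta-A\sat\xi$, wherever it is nonzero. Thus
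\begin{equation}\label{errors}
\|a-Ac(\theta)\|_{C^2}+\|\zeta-A\sat\xi\|_\infty\le3RA_0e^{-\tau}.
\end{equation}
As functions of $\theta$, the pair $(v,\mu)$ solves \eqref{cycle} with $b=u/A$, and
\[
\|b-y(\theta)\|_{2,p}=A^{-1}\big\|v+H(a-Ac(\theta))+H\iota(A,\mu,\zeta)\big\|_{2,p}\le C_2\big(\delta+e^{-\tau/2}\big).
\]
The constant $C_2$ is independent of $\delta$ and $\lambda$. Fix $\delta$ with $C_2\delta\le\varrho/2$. Then Theorem~\ref{thm:flush} applies for $\tau\ge\tau_1$, where $\tau_1$ is a constant. On $[0,\tau_1]$, we use \eqref{Wgrowth}. Altogether, $W\le CA_0e^{-\nu\tau}$.

\paragraph{Step 3. Decay of the speed.} By the last bound, \eqref{errors} and the choice of $R$,
\[
N\le A/8+C_3A_0e^{-\nu\tau}.
\]
Whenever $Ae^{\nu\tau}\ge3C_3A_0$, this gives $2N<A$, so the derivative of $Ae^{\nu\tau}$ vanishes. Hence $A_0\le Ae^{\nu\tau}\le CA_0$. The lower bound yields $\frac{d}{dt}e^{\nu\tau}\ge\nu A_0$, and the upper bound then gives
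\[
A(t)\le\frac{CA_0}{1+\nu A_0(t-t_0)} .
\]
Together with \eqref{entry}, this proves \eqref{decay}.

\paragraph{Step 4. Global existence.} Local solutions exist by Theorem~\ref{thm:exist} if $u_0\ne0$, and $u=0$ is a solution if $u_0=0$. Let $u$ be a solution on $[0,t_*)$ with $t_*<\infty$. By \eqref{decay}, it is bounded in $X$. Hence $u\cdot n$ is Lipschitz in time with values in $\cG$, and $Pu$ is Lipschitz with values in $W^{1,p}$. By interpolation, $u$ is an admissible drift on $[0,t_*]$. Theorem~\ref{thm:apriori} shows that $Pu\in C([0,t_*];Y)$. So $u$ has a limit in $X$ at $t_*$ and can be continued. Every maximal solution is therefore global. \qed

\section{The inflow problem and its decay}\label{sec:aux}
\subsection{Setup (conclusion of Theorem~\ref{thm:apriori})}\label{sec:setup}
We use a standard consequence of the Hodge decomposition \cite{KY}. Let $Z$ be the finite-dimensional space of curl-free fields in $Y$, and let $\Pi$ be the $L^2$-projector onto $Z$. There is a linear operator $\mathcal B$, bounded from $W^{j,p}$ to $W^{j+1,p}$ for $j=0,1$ and with divergence-free tangential values, such that
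\begin{equation}\label{hodge}
v=\mathcal B\curl v+\Pi v\quad\text{for all divergence-free tangential }v\in W^{1,p}.
\end{equation}

The following facts on transport are classical (cf.\ \cite{Ba,Bo}). We recall the argument, since nothing is assumed about the set $\{b\cdot n=0\}$.

\begin{lmm}\label{lem:transport}
Let $O$ be $\Omega$ or $\HH$, $I=[0,t_*]$, and $b\in C(I;C^1_b(\overline O))$. Let $z_0\in L^p$, $G\in L^\infty(I;L^p)$, and $k\in L^p(I\times\partial O)$. There is a unique weakly continuous $z\in L^\infty(I;L^p)$ with
\[
\partial_tz+b\cdot\nabla z=G,\qquad z(0)=z_0,\qquad z=k\ \text{ on the inflow}.
\]
It is given by integration along characteristics, belongs to $C(I;L^p)$, and satisfies, for $s\le t$,
\begin{equation}\label{Lp}
\|z(t)\|_{L^p}^p\le\|z(s)\|_{L^p}^p+\int_s^t\!\!\int_O\big(|z|^p\dv b+p|z|^{p-2}z\cdot G\big)+\int_s^t\!\!\int_{\partial O}(b\cdot n)_-|k|^p .
\end{equation}
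For fixed data, $b\mapsto z$ is continuous from $C(I;C^1_b)$ to $C(I;L^p)$.
\end{lmm}
\begin{proof}
Extend $b$ to $\R^3$ by a linear extension operator, and fix $t$. Consider the map that sends $(s,x)\in[0,t]\times\partial O$ to the position, at time $t$, of the particle located at $x$ at time $s$. It is $C^1$, with Jacobian comparable to $|b\cdot n|$. By the area formula, the image of $\{b\cdot n=0\}$ is a null set. So for almost every $x\in O$, the backward trajectory from $(t,x)$ either stays in $O$ up to time $0$, or first meets $\partial O$ transversally at a positive time.

In flow coordinates around such a trajectory, \eqref{trace} says that $z$ starts from $z_0$ or $k$ and has derivative $G$. This proves uniqueness, and the same formula defines a solution. A change of variables gives \eqref{Lp}, where the contribution of the particles that leave has been dropped.

Both alternatives are stable under perturbations of $(t,b)$. For continuous compactly supported data, the continuity of $(t,b)\mapsto z(t)\in L^p$ thus follows by dominated convergence. General data are approximated in $L^p$, using \eqref{Lp}.
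\end{proof}

\begin{lmm}\label{lem:L}
The operator $\cL\colon W^{j,p}(\HH)\to W^{j-1,p}(\HH)$ is an isomorphism for $j=0,1$. If $b,q\in C^1_b(\overline\HH)$ and $f\in W^{1,p}(\HH)$, then $\mathcal C_bf:=b\cdot\nabla\cL f-\cL(b\cdot\nabla f)$ satisfies
\[
\|\mathcal C_bf\|_{L^p}\le C\|b\|_{C^1}\|f\|_{1,p},\qquad\text{and}\qquad \|[\cL,q]f\|_{L^p}\le C\|q\|_{C^1}\|f\|_{L^p}.
\]
\end{lmm}
\begin{proof}
The scalar operator $\Lambda-\partial_3$ is an isomorphism from $W^{j,p}(\HH)$ onto $W^{j-1,p}(\HH)$; see \cite[Section 1]{Gr}. On $L^p$, its inverse is $z\mapsto\int_0^\infty e^{-s\Lambda}z(\cdot,x_3+s)\,ds$. Put $\eta=f'-\Lambda^{-1}\nabla'f_3$. Using $\Delta_{x'}=1-\Lambda^2$, one obtains from \eqref{L} the triangular system
\[
(\Lambda-\partial_3)\eta=(\cL f)'-\Lambda^{-1}\nabla'(\cL f)_3,\qquad (\Lambda-\partial_3)f_3=(\cL f)_3+\dv'\eta .
\]
Since $\Lambda^{-1}\nabla'$ is bounded on all the spaces involved, the first claim follows. Next,
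\[
\mathcal C_bf=(\partial_3b\cdot\nabla)f+\sum_{i=1}^3[b_i,T]\partial_if,\qquad [\cL,q]f=-(\partial_3q)f+[T,q]f .
\]
These identities extend from smooth $f$ by density. The entries of $T$ have symbols in $S^1(\R^2)$. Calder\'on's commutator estimate (see \cite[Section 3.6]{Ta}) therefore gives $\|[T,q]\|_{L^p(\R^2)\to L^p(\R^2)}\le C\|q\|_{C^1}$. Apply it on each plane $\{x_3=\mathrm{const}\}$.
\end{proof}

By Lemma~\ref{lem:L} and the second line of \eqref{L}, every $f\in W^{1,p}(\Omega;\R^3)$ satisfies
\begin{equation}\label{elliptic}
C^{-1}[f]\le\|f\|_{1,p}\le C\big([f]+\|f\|_{L^p}+\|\dv f\|_{L^p}\big).
\end{equation}
Below, differential inequalities are meant in integrated form, between any two times.

\begin{lmm}\label{lem:basic}
Let $b$ be admissible, and let $q$ be a smooth function with $q\ge q_0\in\R$. Suppose that $f\in L^\infty(I;W^{1,p})\cap C(I;L^p)$ solves
\[
\partial_tf+b\cdot\nabla f+qf=G\in L^\infty(I;W^{1,p}),\qquad \cA f=k\ \text{ on the inflow},
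\]
with $k\in L^\infty(I;L^p(\Gc))$. Then $\cA f$ and $\nabla((1-\varphi)f)$ belong to $C(I;L^p)$, and
\begin{multline*}
\frac d{dt}[f]^p\le-pq_0[f]^p+C\|b\|_{L^\infty}\|k\|_{L^p}^p\\
+C\big(\|b\|_{C^1}\|f\|_{1,p}+\|G\|_{1,p}+\|q\|_{C^1}\|f\|_{L^p}\big)[f]^{p-1},
\end{multline*}
where $C$ depends only on the geometry and on $p$. (We assume $|q_0|\le\|q\|_{C^1}$.)
\end{lmm}
\begin{proof}
The field $f_1=(\varphi f)^\flat$ solves $\partial_tf_1+\widehat b\cdot\nabla f_1+\widehat qf_1=G_1$ on $\HH$. Here $\widehat q\ge q_0$ extends $q$ from $\supp\varphi$, and
\[
\|G_1\|_{1,p}\le C\big(\|G\|_{1,p}+\|b\|_{C^1}\|f\|_{1,p}\big).
\]
Consequently,
\[
(\partial_t+\widehat b\cdot\nabla+\widehat q)\cL f_1=\mathcal C_{\widehat b}f_1-[\cL,\widehat q]f_1+\cL G_1 .
\]
Apply Lemmas~\ref{lem:transport} and~\ref{lem:L} to the first two components. The field $\nabla((1-\varphi)f)$ solves a transport equation on $\Omega$ with the damping $q$ and a right-hand side obeying the same bound. It vanishes near $\overline{\Gc}$, hence on the inflow. Adding the two inequalities \eqref{Lp} concludes the proof.
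\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:apriori}]
The equivalence of norms follows from \eqref{hodge}, \eqref{elliptic}, and the inequality $\|\curl w\|_{L^p}\le\varepsilon\|w\|_{2,p}+C_\varepsilon\|w\|_{L^2}$. The field $f=\curl w$ solves
\begin{equation}\label{vort}
\partial_tf+b\cdot\nabla f=f\cdot\nabla b+\curl F .
\end{equation}
Since $W^{1,p}$ is an algebra, we may apply Lemma~\ref{lem:basic} with $q=0$. It remains to add the bound $\|\partial_tw\|_{L^2}\le C(\|b\|_{2,p}\|w\|_Y+\|F\|_{2,p})$.
\end{proof}

\subsection{Convection strategy}
The flushing flow is a periodic version of the return-method trajectories of \cite{C96,G00}.

\begin{lmm}\label{lem:y}
There is a smooth field $y(\theta,x)$ on $\R\times\R^3$, $1$-periodic in $\theta$ and compactly supported in $x$, with the following properties. Its flow starting at $\theta=0$ is denoted by $\cY_\theta$.
\begin{enumerate}
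\item In $\Omega$, $y(\theta)$ is a harmonic gradient, and $c(\theta)=y(\theta)\cdot n$ is supported in $\overline{\Gc'}$.
\item One has $y=0$ for $\theta$ near $[0,1/4]$, and $\cY_1=\mathrm{id}$.
\item For each $x\in\overline\Omega$, there is $\theta\in(1/4,1)$ with $\cY_\theta(x)\notin\overline\Omega$.
\item There is a smooth $\phi$, $1$-periodic in $\theta$, with $(\partial_\theta+y\cdot\nabla)\phi\le-1$ on $\R\times\overline\Omega$.
\end{enumerate}
\end{lmm}
\begin{proof}
\emph{Step 1. Available directions.} Push $\Gamma$ slightly outwards inside $\Gc'$, on each component. This gives a smooth connected domain $\Omega'\supset\Omega$, each of whose boundary components contains points outside $\overline\Omega$. Fix a ball $B\Subset\Omega'\setminus\overline\Omega$. For $g\in L^p(\Omega')$ of mean zero, let $q_g$ solve $\Delta q_g=g$ in $\Omega'$ with $\partial_nq_g=0$. Let $\mathcal V$ be the space of all fields $\nabla q_g$ with $g\in C_c^\infty(B)$.

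For $x\in\overline\Omega$, let $T_x$ be $\R^3$ if $x\in\Omega'$, and the tangent plane if $x\in\partial\Omega'$. We claim that the values of $\mathcal V$ at $x$ span $T_x$. Suppose that $e\in T_x$ is orthogonal to them. Since $p>3$, the functional $g\mapsto e\cdot\nabla q_g(x)$ is represented by some $h\in L^{p'}(\Omega')$. It vanishes on $\Delta C_c^\infty(\Omega'\setminus\{x\})$, so $h$ is harmonic in the connected set $\Omega'\setminus\{x\}$. As $h$ is constant on $B$, it is constant. Hence $e\cdot\nabla q(x)=0$ for every smooth $q$ with $\partial_nq=0$, which forces $e=0$.

\emph{Step 2. The flow.} Consider the orbits of the group generated by the flows of $\mathcal V$. Each lies in $\Omega'$ or in one component of $\partial\Omega'$. By Step 1, every point of $\overline\Omega$ is relatively interior to its orbit. An orbit contained in $\overline\Omega$ would thus be open and closed in $\Omega'$, or in a component of $\partial\Omega'$. This is impossible, since these sets are connected and not contained in $\overline\Omega$.

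Hence each $x\in\overline\Omega$, together with a neighborhood, is taken out of $\overline\Omega$ by a finite composition of flows. Finitely many such compositions suffice, by compactness. Extend the fields involved to $C_c^\infty(\R^3)$. Then run each composition forwards and backwards, one after another, with smooth time profiles supported in $(1/4,1)$. This gives properties 1--3.

\emph{Step 3. The weight.} Take a smooth $\chi$ that vanishes on $\overline\Omega$ and is positive elsewhere. Then $\overline\chi=\int_0^1\chi\circ\cY_s\,ds$ is positive on $\R^3$. Define a periodic function $\phi$ by
\[
\phi(\theta,\cY_\theta(x))=C\int_0^\theta\big(\chi(\cY_s(x))-\overline\chi(x)\big)\,ds .
\]
On $\overline\Omega$, one has $(\partial_\theta+y\cdot\nabla)\phi=-C\,\overline\chi\circ\cY_\theta^{-1}$, which is at most $-1$ for large $C$.
\end{proof}

Along this flow, the homogeneous inflow law removes data that are small in $L^2$, even if they are not small in $Y$.

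\begin{lmm}\label{lem:high}
For each $\varepsilon>0$, there are an integer $L\ge2$ and $\eta>0$ with the following property. Let $w\in C([1/4,L];Y)$ solve \eqref{lin} with $k=0$, and assume
\[
\|w(1/4)\|_Y\le1,\qquad \|w(1/4)\|_{L^2}\le\eta,\qquad \|b-y\|_{2,p}\le\eta,\qquad \|F\|_{2,p}\le\eta .
\]
Then $\|w(L)\|_Y\le\varepsilon$.
\end{lmm}
\begin{proof}
\emph{Step 1. Weighted estimate.} Write $r=b-y$ and $\omega=\curl w$. Let $K\ge1$, assume $\|r\|_{2,p}\le1/K$, and put $\sigma=e^{K\phi}$ and $f=\sigma\omega$. By \eqref{vort},
\[
\partial_\theta f+b\cdot\nabla f+qf=f\cdot\nabla b+K(r\cdot\nabla\phi)f+\sigma\curl F,
\]
where $q=-K(\partial_\theta+y\cdot\nabla)\phi\ge K$. The right-hand side is bounded in $W^{1,p}$ by $C\|f\|_{1,p}+C_K\|F\|_{2,p}$, with $C$ independent of $K$. Since $\dv f=\nabla\sigma\cdot\omega$, estimate \eqref{elliptic} gives $\|f\|_{1,p}\le C[f]+C_K\|\omega\|_{L^\infty}$.

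To find the inflow value of $\cA f$, extend $\sigma$ from $\supp\varphi$ to a smooth function $\widehat\sigma$ on $\HH$ with bounded derivatives. Then
\[
\cA f=\widehat\sigma\,\cA\omega+\big([\cL,\widehat\sigma](\varphi\omega)^\flat\big)' .
\]
The first term vanishes on the inflow. The second is $W^{1,p}$ in $(\theta,x)$. By the commutator estimate on $\partial\HH$, its trace is bounded in $L^p$ by $C_K\|\omega\|_{L^\infty}$. Lemma~\ref{lem:basic} and Young's inequality now yield
\[
\frac d{d\theta}[f]^p\le-(pK-C)[f]^p+C_K\big(\|\omega\|_{L^\infty}+\|F\|_{2,p}\big)^p .
\]
Fix $K$ with $pK-C\ge p$. As $\sigma$ is periodic, we obtain, with $C_4$ independent of $L$,
\begin{equation}\label{quasi}
\|w(L)\|_Y\le C_4e^{-L}\|w(1/4)\|_Y+C_4\sup_{[1/4,L]}\big(\|w\|_{C^1}+\|F\|_{2,p}\big).
\end{equation}
Fix $L$ with $C_4e^{-L}\le\varepsilon/2$.

\emph{Step 2. Compactness.} Suppose that no $\eta$ works, and take counterexamples $(w_j,b_j,F_j)$ with $\eta=1/j$. By \eqref{apriori}, $w_j$ is bounded in $L^\infty(Y)$, so $\partial_\theta w_j$ is bounded in $L^\infty(W^{1,p})$. A subsequence converges in $C([1/4,L];C^1(\overline\Omega))$ to some $w\in L^\infty(Y)$ with $w(1/4)=0$.

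The functions $z_j=\cA\curl w_j$ and $(\partial_\theta+\widehat{b_j}\cdot\nabla)z_j$ are bounded in $L^\infty(L^p)$. Each compact subset of $\{y\cdot n<0\}$ lies in $\{b_j\cdot n<0\}$ for large $j$. So we can pass to the limit in \eqref{trace}, and $w$ solves \eqref{lin} with $b=y$, $F=0$ and $k=0$. By \eqref{apriori} and Gr\"onwall's inequality, $w=0$. Then \eqref{quasi} gives $\|w_j(L)\|_Y\le\varepsilon$ for large $j$, a contradiction.
\end{proof}

\subsection{Divide and control (conclusion of Theorem~\ref{thm:flush})}\label{sec:divide}
The large scales are deleted by cutting the potential of the vorticity, following the idea of \cite{R}.

\begin{lmm}\label{lem:ref}
Let $E\subset Y\cap C^\infty(\overline\Omega)$ be finite-dimensional. There are linear maps $\cR(\theta)\colon E\to Y$, $\theta\ge1/4$, such that $w=\cR(\theta)\mu$ is smooth in $(\theta,x)$ and
\[
\partial_\theta w+P(\curl w\times y)=0,\qquad w=\mu\ \text{ for }\theta\text{ near }1/4,\qquad w=0\ \text{ for }\theta\ge1 .
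\]
\end{lmm}
\begin{proof}
By Lemma~\ref{lem:y}, there are finitely many $\chi_l\in C_c^\infty(\R^3)$ with $\sum\chi_l=1$ on $\overline\Omega$, and open intervals $I_l\Subset(1/4,1)$, such that $\cY_\theta(\supp\chi_l)\cap\overline\Omega=\emptyset$ for $\theta\in I_l$. Extend the elements $\mu\in E$ linearly to smooth fields on $\R^3$. Let $m_l$ be the one-form $\chi_l\mu$ transported by $y$, that is,
\[
\partial_\theta m_l+\curl m_l\times y+\nabla(y\cdot m_l)=0,\qquad m_l(1/4)=\chi_l\mu .
\]
It is supported in $\cY_\theta(\supp\chi_l)$. Let $\beta_l(\theta)$ be smooth, equal to $1$ before $I_l$ and to $0$ after $I_l$. Then $\beta_l'm_l=0$ in $\Omega$, and $w=P\big(\sum_l\beta_lm_l|_\Omega\big)$ has the required properties.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:flush}]
\emph{Step 1. Constructions.} Extend $v\in Y$ to a large torus, take the $j$-th Fej\'er mean, restrict to $\Omega$, and apply $P$. This defines finite-rank operators $S_j$ with smooth values. They are continuous from $L^2$ to $Y$, and $\|S_j\|_{Y\to Y}\le C_5$ uniformly in $j$. Since $Y$ embeds compactly in $L^2$, we also have $\|\mathrm{id}-S_j\|_{Y\to L^2}\to0$.

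Fix $\varepsilon\in(0,1)$ with $\varepsilon(3C_5+4)\le1/2$, and set $C_6=2C_5+3$. Let $(L,\eta)$ be given by Lemma~\ref{lem:high} for $\varepsilon/C_6$. Choose $S=S_j$ with $\|\mathrm{id}-S\|_{Y\to L^2}\le\eta/2$, and let $E$ be its range. Choose $M>0$ with
\[
e^{-M}(1+C_5)\le\min\{\eta/4,\varepsilon/2\}.
\]
Let $\beta\ge0$ be smooth and $L$-periodic, with $\int_0^L\beta=M$, and supported in $(0,1/4)$ modulo $L$. Extend $\cR$ from $[1/4,L]$ to a smooth $L$-periodic family, by taking scalar multiples of the identity on $[0,1/4]$. Let $\cK(\theta)\mu$ be the trace of $\cA\curl(\cR(\theta)\mu)$ on $\overline{\Gc}$.

Let $(v,\mu)$ solve \eqref{cycle} on $[0,L]$, and put $\mathcal E(\theta)=\|v(\theta)\|_Y+\|\mu(\theta)\|_Y$. By \eqref{apriori}, $\mathcal E\le C\mathcal E(0)$ on $[0,L]$ when $\varrho\le1$. By linearity, we may assume $\mathcal E(0)=1$. Below, $o(1)$ tends to zero as $\varrho\to0$, uniformly over all such solutions.

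\emph{Step 2. Recording.} On $[0,1/4]$, we have $y=0$, so $\|b\|_{2,p}\le\varrho$. By \eqref{apriori} and the equation for $v$,
\[
\|v(\theta)\|_Y\le1+o(1),\qquad \|v(\theta)-v(0)\|_{L^2}=o(1).
\]
Integrating the equation for $\mu$, we find that $\mu_*=\mu(1/4)$ satisfies
\begin{equation}\label{record}
\|\mu_*-Sv(0)\|_Y\le e^{-M}(1+C_5)+o(1).
\end{equation}

\emph{Step 3. Deleting.} On $[1/4,L]$, we have $\mu=\mu_*$. The difference $w=v-\cR(\theta)\mu_*$ solves \eqref{lin} with
\[
k=0,\qquad F=-\curl(\cR(\theta)\mu_*)\times(b-y),\qquad \|F\|_{2,p}=o(1).
\]
For small $\varrho$, Step 2 gives $\|w(1/4)\|_Y\le C_6$ and $\|w(1/4)\|_{L^2}\le\eta$. Apply Lemma~\ref{lem:high} to $w/C_6$, and note that $w(L)=v(L)$. Together with \eqref{record}, and after undoing the normalization, we get
\[
\|v(L)\|_Y\le\varepsilon\mathcal E(0),\qquad \|\mu(L)\|_Y\le C_5\|v(0)\|_Y+\varepsilon\mathcal E(0).
\]

\emph{Step 4. Iteration.} By periodicity, these bounds hold on every cycle. Applying them twice gives
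\[
\mathcal E(2L)\le2\varepsilon\mathcal E(L)+C_5\|v(L)\|_Y\le\big(2\varepsilon(C_5+2\varepsilon)+C_5\varepsilon\big)\mathcal E(0)\le\tfrac12\mathcal E(0).
\]
On intervals of length at most $2L$, the growth of $\mathcal E$ is bounded by \eqref{apriori}. The theorem follows with $\nu=(\log2)/(2L)$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:exist}}\label{sec:exist}
Composing with the radial retraction onto a small ball around $u_0$, we may assume that $F_1$ and $F_2$ are bounded and globally Lipschitz. A solution of the modified system solves the original one for a short time.

\paragraph{Step 1. Frozen drift.} The unknown is
\[
\Xi=(z,f_2,h,g)\in\mathcal W:=L^p(\HH;\R^3)\times W^{1,p}(\Omega;\R^3)\times Z\times\cG .
\]
Writing $\sharp$ for the pull-back to $\Omega\cap U$, we associate with it
\[
f_1=\cL^{-1}z,\qquad \omega=\varphi_1f_1^\sharp+f_2,\qquad u=\mathcal B\omega+h+Hg\in X .
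\]
At this stage, $\omega$ need not be the curl of $u$. With $\omega_0=\curl u_0$, the initial value is
\[
\Xi_0=\big(\cL(\varphi\omega_0)^\flat,\ (1-\varphi)\omega_0,\ \Pi Pu_0,\ u_0\cdot n\big),
\]
which corresponds to $u=u_0$ by \eqref{hodge}.

Let $\mathcal D$ be the closed convex set of all $b\in C([0,t_*];C^1(\overline\Omega))$ of norm at most $B$ with $\supp(b\cdot n)\subset\overline{\Gc}$. Given $b\in\mathcal D$, consider
\begin{equation}\label{system}
\begin{aligned}
&\partial_tz+\widehat b\cdot\nabla z=\mathcal C_{\widehat b}f_1+\cL G_1,\qquad G_1=f_1\cdot\nabla\widehat u+((u\cdot\nabla\varphi)\omega)^\flat,\\
&z=\big(F_2(u),\Lambda^{-1}(f_1)_3\big)\ \text{ on the inflow},\\
&\partial_tf_2+(1-\varphi_0)b\cdot\nabla f_2=f_2\cdot\nabla u-(u\cdot\nabla\varphi)\omega,\\
&\dot h=-\Pi(\omega\times u),\qquad \dot g=F_1(u).
\end{aligned}
\end{equation}
On bounded subsets of $\mathcal W$, the right-hand sides of the evolution equations are Lipschitz in $\Xi$ with values in $\mathcal W$. The inflow data are Lipschitz with values in $C(\overline{\Gc})$. We solve the first equation by Lemma~\ref{lem:transport}. The drift $(1-\varphi_0)b$ is tangential, so the equation for $f_2$ is solved in $W^{1,p}$ by composition with a $C^1$ flow.

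Evaluating the right-hand sides and the inflow data at a given $\Xi$ thus defines a map on $C([0,t_*];\mathcal W)$. Consider the ball of radius $2\|\Xi_0\|+1$, and choose $B$ so that $\|u\|_{C^1}\le B$ on it. By \eqref{Lp}, for small $t_*$ the map preserves this ball and has Lipschitz constant $O(t_*^{1/p})$, uniformly in $b\in\mathcal D$. Hence \eqref{system} has a unique solution $\Xi_b$ in the ball. For fixed $\Xi$, the map depends continuously on $b$, by Lemmas~\ref{lem:transport} and~\ref{lem:L} and the $C^1$ convergence of flows. So $b\mapsto\Xi_b$ is continuous.

\paragraph{Step 2. Fixed point.} The first equation of \eqref{system} says that $\cL$ annihilates
\[
f_1(t)-f_1(0)+\int_0^t(\widehat b\cdot\nabla f_1-G_1)\in L^p .
\]
Since $\cL$ is injective on $L^p$, we obtain $\partial_tf_1+\widehat b\cdot\nabla f_1=G_1$. Thus $\partial_t\omega$ is bounded in $L^p$, and $\partial_tu$ is bounded in $W^{1,p}$. As $u$ is bounded in $W^{2,p}$, the continuous map $b\mapsto u$ sends $\mathcal D$ into a compact subset of $\mathcal D$. Schauder's theorem provides a fixed point $b=u$.

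\paragraph{Step 3. Equations satisfied by the fixed point.} Integrating along characteristics shows that $f_1^\sharp$ and $f_2$ are supported within distance $O(t_*)$ of $\supp\varphi$ and $\supp(1-\varphi)$, respectively. For small $t_*$, we therefore have $\varphi_1=1$ near $\supp f_1^\sharp$ and $\varphi_0=0$ near $\supp f_2$. Adding the equations for $f_1^\sharp$ and $f_2$ gives
\begin{equation}\label{helm}
\partial_t\omega+u\cdot\nabla\omega-\omega\cdot\nabla u=0 .
\end{equation}
The field $f_2-(1-\varphi)\omega$ solves the same linear equation. It vanishes initially and near $\overline{\Gc}$, hence identically, by \eqref{Lp}. So $f_1=(\varphi\omega)^\flat$, and $\cA\omega=F_2(u)$ on the inflow.

Since $\dv u=0$, equation \eqref{helm} implies $(\partial_t+u\cdot\nabla)\dv\omega=0$. Near $\overline{\Gc}$, we have $z_3=-\dv\omega+\Lambda^{-1}(f_1)_3$, and the last term is $W^{1,p}$ in $(t,x)$. The third inflow condition in \eqref{system} thus says that $\dv\omega=0$ on the inflow. By Lemma~\ref{lem:transport}, $\dv\omega=0$ everywhere, and \eqref{helm} becomes $\partial_t\omega+\curl(\omega\times u)=0$.

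Finally, define
\[
v(t)=Pu_0-\int_0^tP(\omega\times u)\in W^{1,p}.
\]
Then $\curl v=\omega$ and $\Pi v=h$. By \eqref{hodge}, $v=\mathcal B\omega+h=Pu$. Hence $\omega=\curl u$, and $u\in C([0,t_*];X)$ solves \eqref{lamb} and \eqref{closed}. \qed

\end{document}
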